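\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bT}{\partial_T\mathbb{X}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Wey}{\mathsf{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\title[Polynomial minimal surfaces and polygons in the Tits boundary]{Polynomial minimal surfaces in symmetric spaces\\ and polygons in the Tits boundary}
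\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the correspondence between polynomial differentials and polygons to minimal surfaces in nonpositively curved symmetric spaces of any rank. The polygons are the closed geodesics of the Tits boundary. We prove that a complete immersed minimal surface of finite topology has finite total curvature exactly when its Hitchin differentials are meromorphic at punctures, and exactly when its ends are asymptotic to polygons. We then solve the asymptotic Plateau problem in spaces of non-compact type: a polygon bounds a polynomial minimal plane if it lies in no closed hemisphere and spends length at most $\pi$ in each open hemisphere. These conditions are generic among regular polygons of length greater than $2\pi$ whose type has a rotational symmetry. The main tool is a calibration built from Busemann functions, which applies when the rank exceeds the dimension of the surface. As an application, the least nonzero total absolute curvature of a complete minimal immersion in an irreducible space of higher rank is $2\pi/h$, where $h$ is the Coxeter number.
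\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background}
Han--Tam--Treibergs--Wan showed that a harmonic embedding $\C\to\mathbf H^2$ with polynomial Hopf differential fills an ideal polygon \cite{HTTW95}. Analogues are now known for affine spheres \cite{DW15}, for maximal surfaces in pseudo-hyperbolic spaces \cite{Tam19,TW24,Mor25}, and for almost-complex curves in $\mathbf S^{2,4}$ \cite{Eva24}. Most recently, Evans--Moriani proved that a complete maximal surface in $\mathbf H^{2,2}$ is bounded by a lightlike polygon precisely when it is a plane with polynomial quartic differential, and they parametrized all such surfaces \cite{EM26}.

Each of these analogues concerns, through a Gauss map, special minimal planes in a symmetric space of rank two. Each uses an auxiliary geometry to say what a polygon is. The passage from a polygon back to a surface also relies on convexity or positivity in that geometry. A general symmetric space offers no such model.

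There is a parallel story for finite total curvature. In $\R^n$, complete minimal surfaces of finite total curvature have meromorphic Weierstrass data, and their total curvature is read from their ends \cite{CO67,JM83}. In $\mathbf H^2\times\R$ they are characterized by polygonal asymptotic boundaries \cite{HR06,HNST15,HMR19}. Gromov \cite[\S8.3]{Gro83} and Kloeckner--Mazzeo \cite[\S6]{KM17} asked for the asymptotic behavior of minimal submanifolds in general symmetric spaces. Kleiner--Lang solved an asymptotic Plateau problem for currents whose dimension \emph{equals} the rank \cite{KL20}. For surfaces, this again means rank two.

In this paper we treat both stories together, in every rank.

\subsection{Main results}
Let $\X=\G/\K$ be a simply connected symmetric space of nonpositive curvature, with base point $o$, Cartan decomposition $\g=\mathfrak k\oplus\p$, Cartan subspace $\fa$ and Weyl group $\Wey$. Let $\bT$ be its ideal boundary with the Tits angle $\angle$.

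A \emph{minimal surface} is a nonconstant, weakly conformal harmonic map $f:\Sigma\to\X$ from a connected Riemann surface. Let $P_1,\dots,P_\ell$ be basic homogeneous generators of $\C[\p]^\K\cong\C[\fa]^\Wey$, of degrees $d_1,\dots,d_\ell$. The \emph{Hitchin differentials} of $f$ are the holomorphic $d_i$-differentials $q_i=P_i(\partial f)$. A \emph{polynomial minimal plane} is a minimal surface $\C\to\X$ whose Hitchin differentials are polynomial.

\begin{definition}[Polygons]
A \textbf{polygon} of length $L$ is a closed unit speed local geodesic $\gamma:\R/L\Z\to\bT$. Write $c_t$ for the ray from $o$ to $\gamma(t)$. An end of $f$ is \textbf{asymptotic to} $\gamma$ if it has a homeomorphic parametrization by $[r_0,\infty)\times\R/L\Z$ in which
\[ d\big(f(r,t),c_t(r)\big)=o(r)\quad\text{uniformly in }t\ .\]
\end{definition}

For $\G=\mathsf{SO}_0(2,3)$, the Tits boundary is the incidence graph of points and photons in $\mathbf{Ein}^{1,2}$. A polygon then records the vertices and photons of a lightlike $N$-gon, semi-positive or not, and $L=N\pi/2$. For $\G=\mathsf{SL}(3,\R)$, it is an $N$-gon in the projective plane, convex or not, and $L=2\pi N/3$.

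\subsubsection{Surfaces of finite total curvature}

\begin{theorem}[Polynomial $\leftrightarrow$ polygon]\label{thm:A}
For a complete minimal surface $f:\Sigma\to\X$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $f$ has finite total curvature and finitely many branch points.
\item $\Sigma$ is a compact Riemann surface with finitely many punctures $p_j$, at which the Hitchin differentials are meromorphic.
\item $\Sigma$ has finite topology and each end is asymptotic to a polygon.
\item $\Sigma$ has finite topology, $f$ is proper, and $\Area f^{-1}(B(o,r))=O(r^2)$.
\end{enumerate}
In this case, let $m_{ij}$ be the pole order of $q_i$ at $p_j$ and let $b$ be the total branching order. The $j$-th end is asymptotic to a polygon of length $L_j=2\pi(\max_i m_{ij}/d_i-1)$, and
\begin{equation}\label{eq:JM}
\int_\Sigma K\,dA=2\pi\big(\chi(\Sigma)+b\big)-\sum_jL_j\ ,\qquad \Area f^{-1}(B(o,r))\sim\frac{r^2}2\sum_jL_j\ .
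\end{equation}
\end{theorem}

For the Gauss map of a maximal surface in $\mathbf H^{2,2}$ with quartic differential of degree $n$, we find $L=(n+4)\pi/2$, matching the $n+4$ vertices in \cite{TW24,Mor25,EM26}.

\subsubsection{The asymptotic Plateau problem}
Our main result produces the surface from the polygon. From here until Corollary \ref{cor:gap}, $\X$ has no Euclidean factor. A \emph{hemisphere} is a ball of radius $\pi/2$ in $\bT$.

\begin{definition}
A polygon $\gamma$ is \textbf{taut} if $\{t:\angle(\eta,\gamma(t))<\pi/2\}$ has measure at most $\pi$ for every $\eta\in\bT$. It is \textbf{full} if it lies in no closed hemisphere.
\end{definition}

\begin{theorem}[Asymptotic Plateau problem]\label{thm:B}
Let $\X$ be a symmetric space of non-compact type, of any rank. For every taut and full polygon $\gamma$, there is a complete, proper, polynomial minimal plane in $\X$ asymptotic to $\gamma$. It is a limit of least-area disks.
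\end{theorem}

To see that the hypotheses are generic, fix a great circle $\gamma_0(t)=\cos t\,e_1+\sin t\,e_2$ in the unit sphere of $\fa$, regarded as an apartment of $\bT$. Call $\gamma_0$ \emph{regular} if it lies in no wall. Its \emph{order} is the largest $m$ such that some element of $\Wey$ rotates it by $2\pi/m$. Let $\mathcal C_L(\gamma_0)$ be the space of polygons of length $L$ with $\gamma(t)\in\G\cdot\gamma_0(t)$ for all $t$. We topologize it by the chambers which the polygon crosses.

\begin{theorem}[Generic polygons]\label{thm:C}
Let $\gamma_0$ be regular of order $m\geq2$, and let $L\in\frac{2\pi}m\Z$ with $L>2\pi$. Then $\mathcal C_L(\gamma_0)$ is a nonempty manifold. The polygons in an open dense subset of it are taut and full, and therefore bound polynomial minimal planes.
\end{theorem}

The condition $m\geq2$ holds for every circle when $-1\in\Wey$, for instance in all Hermitian symmetric spaces. In every irreducible space of higher rank it holds for the circle in a Coxeter plane, which is the type arising from cyclic Higgs bundles.

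We do not address uniqueness, and we do not decide which of the remaining polygons bound planes. Some restriction should be expected: in $\mathbf H^2\times\R$, total curvature $-2\pi$ occurs only for Scherk graphs, which exist only over balanced ideal quadrilaterals \cite{PR14}.

\subsubsection{The least total curvature}
Put $h=\max_id_i$. This is the Coxeter number when $\Wey$ is irreducible.

\begin{corollary}[Curvature gap]\label{cor:gap}
A complete immersed minimal surface in $\X$ with $\int|K|<2\pi/h$ is a totally geodesic flat plane. If $\X$ is irreducible of rank at least two, it contains a properly embedded minimal plane with $\int|K|=2\pi/h$.
\end{corollary}

\subsection{Techniques and related work}
The implication (ii)$\Rightarrow$(iii) of Theorem \ref{thm:A} is a geometric form of the Stokes phenomenon for wild harmonic bundles \cite{BB04,Moc11}. We prove it directly, using estimates of Simpson \cite{Sim90,Sim92} and Mochizuki \cite{Moc16} and an ODE comparison with flats in the spirit of \cite{DW15}. The converse rests on a compactness argument for conformal disks. The links with (i) and (iv) follow classical lines.

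Theorem \ref{thm:B} needs other methods. Wild non-abelian Hodge theory produces harmonic maps from Stokes data \cite{Sab99,BB04}, but these maps need not be conformal. Li--Mochizuki produce harmonic maps from polynomial differentials \cite{LM23}, but without prescribing the polygon. The method of \cite{KL20} uses a Morse lemma which requires the absence of flats of dimension greater than that of the surface.

In its place we use the functions $u_t=-b_{\gamma(t)}$, where $b_\xi$ is the Busemann function of $\xi$. With $u_t^+=\max(u_t-C_0,0)$ for a large constant $C_0$, set
\[ \omega=\frac1\pi\int_0^L du_t^+\wedge d\dot u_t\ dt\ ,\qquad \Phi=d(o,\cdot)^2-\frac2\pi\int_0^L(u_t^+)^2\,dt\ .\]
Tautness implies that the exact form $\omega$ has comass at most one, and that $\Phi$ is subharmonic on every minimal surface. Up to lower order terms, $\omega$ calibrates the cone over $\gamma$ and $\Phi$ vanishes on it. Averaging two-forms built from distance functions is an idea we take from Ivanov's work on minimal fillings \cite{Iva02}. The proof of Theorem \ref{thm:C} uses Stokes groups, as in \cite{Boa14}, and the semistability of weighted configurations at infinity, as in \cite{KLM09}. A local counterpart of the quantization of the lengths $L_j$, for harmonic maps to Euclidean buildings, is due to Breiner--Dees \cite{BD26}.

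\section*{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects standard facts.
\item Section \ref{sec:surfaces} proves Theorem \ref{thm:A}.
\item Section \ref{sec:polygons} proves Theorem \ref{thm:C} and builds a model end for a taut polygon.
\item Section \ref{sec:plateau} proves Theorem \ref{thm:B} and Corollary \ref{cor:gap}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $\rho=d(o,\cdot)$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Symmetric spaces and their boundary}
We refer to \cite{BH99,Ebe96}. The group $\G$ is generated by the transvections of $\X$. Fix an embedding $\g\subset\mathfrak{gl}_n\R$ with $\mathfrak k$ skew and $\p$ symmetric. A point $x=go$ defines the Hilbert--Schmidt norm $|S|_x=|g^{-1}Sg|$ on matrices, and
\begin{equation}\label{eq:norms}
|S|_x\leq e^{Cd(x,x')}|S|_{x'}\ .
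\end{equation}
The Killing field $S\in\g$ has length at most $C|S|_x$ at $x$.

The space $\bT$ is CAT(1). Hence arcs of a polygon of length at most $\pi$ are minimizing, and $L\geq2\pi$. An arc $\gamma|_J$ with $|J|<\pi$ lies in an apartment. There is therefore an isometric embedding $\iota:\C\to\X$ whose ray $r\mapsto\iota(re^{it})$ ends at $\gamma(t)$ for each $t\in J$. We call $\iota$ a \emph{plane for $J$}. The planes parallel to $\iota$ fill a totally geodesic subspace $\mathcal P(\iota)\cong\C\times Y$, where $Y$ is a symmetric space. Its tangent space is the centralizer of the plane.

We normalize Busemann functions by $b_\xi(o)=0$. They are convex and $1$-Lipschitz, and $b_\xi$ has asymptotic slope $-\cos\angle(\xi,\eta)$ along a ray to $\eta$. If $c$ is the ray from $o$ to $\xi$, convexity of $s\mapsto d(x,c(s))^2-s^2$ gives
\begin{equation}\label{eq:ray}
d\big(x,c(\rho(x))\big)^2\leq2\rho(x)\big(\rho(x)+b_\xi(x)\big)\ .
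\end{equation}

Suppose that $\X$ has no Euclidean factor. Each chamber $\mathfrak c\subset\bT$ has a smooth $1$-Lipschitz Iwasawa projection $\mathcal I_{\mathfrak c}:\X\to\fa$. For $\lambda$ in the closed Weyl chamber $\fa^+$, put $b_{\mathfrak c,\lambda}=-\langle\mathcal I_{\mathfrak c},\lambda\rangle$. This is $|\lambda|$ times the Busemann function of the point of $\mathfrak c$ of type $\lambda$. There are positive integer multiples $\mu_i$ of the fundamental weights, and unit highest weight vectors $v_i$ in representations where $\mathfrak k$ is skew and $\p$ is symmetric, such that
\begin{equation}\label{eq:weights}
b_{k\mathfrak c_0,\mu_i}(go)=\log|g^{-1}kv_i|\qquad(k\in\K,\ g\in\G)\ .
\end{equation}
Here $\mathfrak c_0$ is the standard chamber; see \cite[Chapter 6]{BQ16}.

\subsection{Minimal surfaces}
Convex functions restrict to subharmonic functions on a minimal surface in $\X$. Moreover $\Delta\rho^2\geq4$, so $\varphi=\log(1+\rho^2)$ is subharmonic. The induced metric $\lambda^2|dz|^2$ has $K\leq0$, so $\log\lambda$ is subharmonic. By the \emph{monotonicity formula}, a ball of radius $r$ which is centered on the surface and misses its boundary contains area at least $\pi r^2$. Finally, two harmonic maps $f,f'$ from a planar domain satisfy, for any orthonormal frame $(e_i)$,
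\begin{equation}\label{eq:SY}
\tfrac12\Delta\, d(f,f')^2\geq\sum_i\big(|df(e_i)|-|df'(e_i)|\big)^2\ ,
\end{equation}
by the second variation formula for the distance \cite{SY79}.

\subsection{Higgs fields}
Identify tangent vectors with infinitesimal transvections. In a conformal coordinate $w$, the derivative $\phi=\partial_wf$ of a harmonic map is then a function with values in $\g_\C$. We measure matrices in the norm $|\cdot|_f$, for which $\bar\phi$ is the adjoint of $\phi$. The trivial connection on matrices splits as $\nabla+\ad\phi\,dw+\ad\bar\phi\,d\bar w$, with $\nabla$ unitary and $\nabla_{\bar w}\phi=0$.

If $\nabla_{\bar w}S=0$ and $[\phi,S]=0$, then $\partial_wS=\nabla_wS$ and $\partial_{\bar w}S=[\bar\phi,S]$. Flatness gives the Bochner formula
\begin{equation}\label{eq:bochner}
\partial_w\partial_{\bar w}|S|^2=|\nabla_wS|^2+|[\bar\phi,S]|^2\ .
\end{equation}
We also use \emph{Simpson's estimate} (\cite[Lemma 2.7]{Sim92}, \cite[\S2]{Moc16}): if the eigenvalues of $\phi$ are bounded by $M$ on a disk of radius $R$, then $|\phi|\leq C(M+1/R)$ at its center.

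\section{Polynomial minimal surfaces}\label{sec:surfaces}

This section proves Theorem \ref{thm:A}. Euclidean factors are allowed.

\subsection{Meromorphic ends are polygonal}

\begin{proposition}[Asymptotics of an end]\label{prop:end}
Let $f$ be a minimal surface defined on $\{|z|\geq1\}$, with Hitchin differentials meromorphic at $\infty$. Let $\nu\geq-\infty$ be least such that $q_i=O(|z|^{(\nu-1)d_i})\,dz^{d_i}$ for all $i$. If $\nu\leq0$, then $f$ extends smoothly over $\infty$. If $\nu>0$, there are $a>0$ and a polygon of length $2\pi\nu$ such that, in the coordinate $w=z^\nu=re^{it}$,
\[ d(f,c_t(ar))=o(r)\qquad\text{and}\qquad f^*g_\X=(a^2+o(1))\,|dw|^2\ .\]
\end{proposition}

\begin{proof}
If $\nu\leq0$, Simpson's estimate gives $|\partial_zf|\leq C/|z|$. The subharmonic function $\varphi$ is then $o(\log|z|)$, hence bounded. Solve the Dirichlet problem on $\{|z|\geq1\}\cup\{\infty\}$ with the boundary values of $f$. The distance from $f$ to the solution is bounded and subharmonic, and it vanishes on $|z|=1$. Hence it is zero.

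Now let $\nu>0$. We let $|w|\to\infty$ with $\arg w$ bounded. Each $P_i(\phi)$ converges, and the limits are the values $P_i(v)$ at some nonzero $v\in\fa_\C$. Conformality gives $\langle v,v\rangle=0$. The eigenvalues of $\phi$ converge to those of $v$. Thus $\phi$ is bounded by Simpson's estimate, and its covariant derivatives are bounded by elliptic regularity.\medskip

\textbf{Step 1: the leading part of $\phi$ is almost constant.} For an eigenvalue $\mu$ of $v$, let $S_\mu$ be the spectral projection of $\phi$ for the eigenvalues near $\mu$. Put $\phi_0=\sum\mu S_\mu$. In an orthonormal frame coming from $\G$, the semisimple part of $\phi$ is $\K_\C$-conjugate to an element of $\fa_\C$ near $v$ \cite{KR71}. Then $\phi_0$ is the same conjugate of $v$, so it lies in $\p_\C$.

Each $S=S_\mu$ is a contour integral of a bounded resolvent of $\phi$. It therefore satisfies \eqref{eq:bochner} and $|[S^*,S]|\leq C|[\bar\phi,S]|$. Writing $S$ in block triangular form shows that $y=|S|^2-\operatorname{rank}S$ satisfies $0\leq2y\leq|[S^*,S]|^2$. So $y$ is bounded and $\Delta y\geq cy$. The maximum principle on disks of radius $|w|/2$ gives $y\leq Ce^{-c|w|}$. Integrate \eqref{eq:bochner} against a cutoff on a unit disk and interpolate with the bounds on higher derivatives. This yields
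\begin{equation}\label{eq:decay}
|d\phi_0|+|\nabla\phi_0|+|[\bar\phi,\phi_0]|\leq Ce^{-c|w|}\ .
\end{equation}

We also have $|\phi-\phi_0|\to0$. Indeed, up to isometries of $\X$, translates of $f$ along any divergent sequence subconverge to a harmonic map on $\C$. In the limit, $|\phi|^2$ is bounded and subharmonic, hence constant. By \eqref{eq:bochner} the limit has $[\bar\phi,\phi]=0$. So $\phi$ is $\K$-conjugate to $v$ and equals $\phi_0$ there. This also proves the claim on the metric.\medskip

\textbf{Step 2: comparison with a constant.} Fix $t_0$. Lift $f(re^{it_0})$ to $g(r)\in\G$ with $A=g^{-1}g'\in\p$. By Step 1, $g^{-1}\phi_0g$ converges exponentially fast to a $\K$-conjugate of $v$, which we may take to be $v$. Then $A\to A_\infty=2\Re(e^{it_0}v)$ and $[A,v]=O(e^{-cr})$. Hence $A=A_0+O(e^{-cr})$, where $A_0(r)\in\p$ commutes with $v$.

We solve $E'=EA-A_0E$ with $E=\exp S$ and $S\in\g$ small. The equation reads
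\[ S'-[S,A_\infty]=F(r,S)\ ,\]
where $F(r,0)=O(e^{-cr})$ and the Lipschitz constant of $F$ in $S$ is $o(1)+O(|S|)$. Choose $c'\in(0,c)$ outside the spectrum of the symmetric operator $\ad A_\infty$. On functions that are $O(e^{-c'r})$ on $[r_0,\infty)$, the left side has a right inverse bounded independently of $r_0$: integrate each eigencomponent from $r_0$ or from $\infty$. For large $r_0$, the contraction principle gives a solution $S=O(e^{-c'r})$.

The curve $g_0=gE^{-1}$ satisfies $g_0^{-1}g_0'=A_0$. So $V=g_0vg_0^{-1}$ is constant, and $|\phi_0-V|_f=O(e^{-c'r})$ along the ray. By \eqref{eq:norms} and \eqref{eq:decay}, turning through an angle $\delta$ multiplies this bound by at most $Ce^{C\delta r}$. Hence $|\phi-V|_f\to0$ on a sector $|t-t_0|\leq\delta$.\medskip

\textbf{Step 3: the polygon.} On this sector, the curves $r\mapsto\exp(-2r\Re(e^{it}V))f(re^{it})$ have speed $o(1)$. Therefore $d(f(w),\iota(w))=o(|w|)$, where
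\[ \iota(w)=\exp(2\Re(wV))\,g_0(r_0)o=g_0(r_0)\exp(2\Re(wv))o\ .\]
Since $v$ is isotropic, $\iota$ is a homothety of ratio $a$ onto a flat plane. Let $\gamma(t)$ be the endpoint of $\iota(re^{it})$. Rays at sublinear distance are asymptotic, so $\gamma(t)$ does not depend on the sector used. Thus $\gamma$ is a local geodesic. It has period $2\pi\nu$ because $f$ is single-valued in $z$.
\end{proof}

\subsection{Polygonal ends have quadratic area growth}

\begin{lemma}\label{lem:quadratic}
An end asymptotic to a polygon is proper and has quadratic area growth.
\end{lemma}

\begin{proof}
Properness is clear. Give the parameter domain the metric $dr^2+r^2dt^2$. It suffices to find $\delta,C$ such that, for large $r$, the disk of radius $\delta r$ about $(r,t)$ has $f$-area at most $Cr^2$. Suppose this fails at $(r_n,t_n)$ with $\delta=1/n$ and $C=n$, where $r_n\to\infty$ and $t_n\to t$.

Take a plane for $(t-1,t+1)$ and rescale all distances by $2/r_n$. The parameter disk of radius $r_n/2$ about $(r_n,t_n)$ becomes the closed unit disk $\overline{\mathbb D}$. Uniformize the corresponding Jordan domain of $\Sigma$. We obtain conformal harmonic maps $f_n$, continuous on $\overline{\mathbb D}$, homeomorphisms $\tau_n$ of $\overline{\mathbb D}$ fixing $0$, and isometric planes $\iota_n$, with $d(f_n,\iota_n\tau_n)\to0$ uniformly.

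Let $h_n$ be the harmonic extension of $\tau_n|_{\partial\mathbb D}$. By \eqref{eq:SY} and the maximum principle, $d(f_n,\iota_nh_n)\to0$ uniformly. Hence $h_n-\tau_n\to0$ uniformly. By Helly's theorem, the boundary values subconverge almost everywhere to a unimodular function. Its harmonic extension $h_\infty$ is the locally smooth limit of the $h_n$. It vanishes at $0$, so it is not constant.

Integrating \eqref{eq:SY} against a cutoff shows that $|df_n(e)|\to|dh_\infty(e)|$ in $L^2_{loc}$ for each unit vector $e$. Thus $h_\infty$ is weakly conformal, so it is holomorphic or antiholomorphic. Choose a circle $|z|=\sigma<1$ on which $|h_\infty|\geq2\delta>0$. For large $n$, the set $\tau_n(\{|z|<\sigma\})$ contains the disk of radius $\delta$. The areas of $f_n$ on $\{|z|<\sigma\}$ are bounded, a contradiction.
\end{proof}

\subsection{The equivalences}
We record one more observation.

\begin{lemma}\label{lem:growth}
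If the circular means of $\varphi\circ f$ are $O(\log|z|)$ as $z\to\infty$, then the Hitchin differentials are meromorphic at $\infty$.
\end{lemma}

\begin{proof}
Since $\varphi$ is nonnegative and subharmonic, it is $O(\log|z|)$. So $\rho$ grows polynomially. As $\Delta\rho^2\geq4$, so do the integrals of $\lambda^2$ over unit disks. As $\lambda^2$ is subharmonic, so does $\lambda$. Finally $|q_i|\leq C\lambda^{d_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (ii). Completeness forces $\nu>0$ at each puncture. Proposition \ref{prop:end} then gives (iii), the value of $L_j$ and the area asymptotics. It also shows that the branch points are finite in number. The circular mean of $\log\lambda$ is convex in $\log|z|$ and equals $(\nu-1)\log|z|+O(1)$. So the total geodesic curvature of large circles tends to $2\pi\nu$. Gauss--Bonnet gives (i) and \eqref{eq:JM}.

Lemma \ref{lem:quadratic} proves (iii)$\Rightarrow$(iv).

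Assume (iv). Logarithmic cutoffs in $\rho$ show that $\Sigma$ is parabolic, so it is a punctured compact surface. Testing $\Delta\varphi$ against cutoffs $\psi(\rho/r)$ and using $|\nabla\varphi|\leq2/\rho$ gives $\int\Delta\varphi<\infty$. Lemma \ref{lem:growth} gives (ii).

Assume (i). Then $\Sigma$ is a punctured compact surface by Huber's theorem \cite{Hub57}. On an unbranched end $\{|z|\geq1\}$, the Riesz measure $\mu$ of $\log\lambda$ is finite. Its potential $\int\log|1-z/\zeta|\,d\mu(\zeta)$ is at most $C\log(1+|z|)$. Hence $\lambda\leq|z^Ne^{g}|$ for an integer $N$ and a holomorphic function $g$. A nowhere vanishing holomorphic function $F$ for which $|F||dz|$ is complete at $\infty$ has at most a pole there \cite[Lemma 9.6]{Oss86}. So $\lambda$ grows polynomially, and (ii) follows.
\end{proof}

\section{Polygons}\label{sec:polygons}

From now on $\X$ has no Euclidean factor.

\subsection{The Busemann functions of a polygon}
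For a polygon $\gamma$, put
\[ u_t=-b_{\gamma(t)}\ ,\qquad W_t=u_t+i\dot u_t:\X\to\C\ ,\]
where the dot is the right derivative in $t$. The polygon is a finite union of arcs, each lying in a chamber. On such an arc, $W_t$ is an Iwasawa projection followed by an orthogonal projection to a plane. Hence \emph{$W_t$ is smooth and $1$-Lipschitz}, and $|W_t|\leq\rho$.

\begin{lemma}[From hemispheres to horoballs]\label{lem:horo}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\gamma$ is taut, there is $C_0\geq0$ such that $I(x)=\{t:u_t(x)>C_0\}$ has measure at most $\pi$ for all $x\in\X$.
\item If $\gamma$ is full, then $\min_tu_t\leq C-c\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:weights}, each $b_{\gamma(t)}$ is a combination, with bounded nonnegative coefficients, of finitely many functions $b_v(go)=\log|g^{-1}v|$. Fix $k_0\in\K$, and let $\chi$ range over the weights occurring in $k_0^{-1}v$. For $k$ near $k_0$, the corresponding components of $k^{-1}v$ stay away from zero. So for all $H\in\fa$,
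\[ b_v(ke^Ho)\geq\max_\chi(-\chi(H))-C=\lim_{s\to\infty}\tfrac1s\,b_v(k_0e^{sH}o)-C\ .\]
Cover $\K$ by finitely many such neighborhoods. We find that each $x$ admits $\eta\in\bT$ with $u_t(x)\leq\rho(x)\cos\angle(\eta,\gamma(t))+C_0$ for all $t$. Now apply tautness.

(ii) The convex function $\max_tb_{\gamma(t)}$ tends to $+\infty$ along every ray. Its sublevel sets are therefore compact, and it grows at least linearly.
\end{proof}

\subsection{Generic polygons}
Let $\mathcal F$ be the manifold of chambers.

\begin{lemma}[Generic triples]\label{lem:triples}
There is a nonzero real analytic function on $\mathcal F^3$ with the following property. Suppose it does not vanish at $(\mathfrak c_1,\mathfrak c_2,\mathfrak c_3)$. Let $\xi_i\in\mathfrak c_i$ lie in the $\G$-orbits of three unit vectors of $\fa$ whose convex hull contains $0$. Then the $\xi_i$ lie in no open hemisphere.
\end{lemma}

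\begin{proof}
Fix $w_1,w_2,w_3\in\Wey$. The triples $(\lambda_i)\in(\fa^+)^3$ with $\sum w_i\lambda_i=0$ form a rational polyhedral cone. It is spanned by finitely many triples of nonnegative integer combinations of the $\mu_j$. For such a triple, \eqref{eq:weights} gives
\[ \sum_ib_{\mathfrak c_i,\lambda_i}(go)=\log|g^{-1}v|\ ,\]
where $v$ is a tensor product of highest weight vectors, determined up to sign by the chambers. When $\mathfrak c_i=w_i\mathfrak c_0$, this convex function is critical at $o$. By Kempf--Ness \cite{KN79}, the complex orbit of $v$ is then closed. So some homogeneous invariant polynomial $Q$ of positive degree has $Q(v)\neq0$.

Thus $|Q(v)|^2$ is a nonzero analytic function on the connected manifold $\mathcal F^3$. Where it does not vanish, the sum above is bounded below. Take the product of these finitely many functions, over all generators and all $(w_i)$. Where the product does not vanish, $\sum b_{\mathfrak c_i,\lambda_i}$ is bounded below for every triple in any of the cones. Its slopes are nonnegative, so $\sum|\lambda_i|\cos\angle(\eta,\xi_i)\leq0$ for all $\eta$.
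\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
\textbf{The space of polygons.} Let $\dots<t_j<t_{j+1}<\dots$ be the times at which $\gamma_0$ meets a wall. Let $R_j$ be the set of roots which change from positive to negative at $t_j$, and $\mathsf N_j$ the corresponding unipotent group. This group fixes $\gamma_0[t_j-\pi,t_j]$. It acts simply transitively on the chambers at $\gamma_0(t_j)$ which are opposite, in the link, to the incoming one. So the local geodesics of our type are exactly the curves with
\[ \gamma=g_j\gamma_0\ \text{ on }[t_j,t_{j+1}]\ ,\qquad g_j=g_{j-1}n_j\ ,\quad n_j\in\mathsf N_j\ .\]
If the recursion starts before $t_j-\pi$, then $\gamma=g_j\gamma_0$ on all of $[t_j-\pi,t_{j+1}]$.

Fix a nonsingular time $a$. The arcs on $[a,a+L-\pi]$ form a connected analytic manifold $\mathcal B_a$, fibered over $\mathcal F$ with fiber $\prod\mathsf N_j$. An arc of length $\pi$ with regular endpoints joins opposite chambers, and any two opposite chambers are joined by exactly one such arc of given type. Hence $\mathcal C_L(\gamma_0)$ is the open subset of $\mathcal B_a$ on which the two end chambers are opposite. An arc of length at least $\pi$ from a given chamber can reach an open dense set of chambers. In particular this subset is nonempty.

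Consider the following finitely many conditions.
\begin{enumerate}[label=(\alph*)]
\item At two nonsingular times at distance $>\pi$ in $\R/L\Z$, the chambers are opposite.
\item At three nonsingular times at mutual distances $>\pi$, the function of Lemma \ref{lem:triples} does not vanish.
\item Every root component of every $\log n_j$ is nonzero.
\end{enumerate}
Each is the nonvanishing of a nonzero analytic function on a suitable $\mathcal B_a$. For (a) and (b), let $a$ be one of the times and use the preceding paragraph. For (c), let $a$ be slightly less than $t_j-\pi$; since $L>2\pi$, the element $n_j$ is a free coordinate on $\mathcal B_a$. So the conditions hold on an open dense set. Let $\gamma$ satisfy them.\medskip

\textbf{Tautness.} Let $I$ be the open set of times spent in an open hemisphere. The hemisphere is convex and contains no antipodal pair. So the components of $I$ have length at most $\pi$, and points of different components are at distance $>\pi$.

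Suppose $I$ has three components, and pick nonsingular times $s_i$ in them. We can shift the $s_i$ by multiples of $2\pi/m$ so that $0$ lies in the convex hull of the $\gamma_0(s_i)$. For even $m$, change signs in a linear relation. For odd $m$, first relabel and shift so that $s_2-s_1$ and $s_3-s_2$ lie in $[0,\pi/m]$. Then move $s_1$ back and $s_3$ forward by $\pi-\pi/m$. This contradicts (b).

Suppose $I$ has two components, and let $s,t$ lie in different ones. If $t-s\in\pi+\frac{2\pi}m\Z$, we may slide both times to be nonsingular. Then $\gamma(s)$ and $\gamma(t)$ are antipodal by (a), which is impossible. So the open interval of differences $t-s$ avoids $\pi+\frac{2\pi}m\Z$. Its length is $|I|$, whence $|I|\leq2\pi/m\leq\pi$.\medskip

\textbf{Fullness.} Suppose $\gamma$ lies in the closed hemisphere about $\eta$. For $t\in(t_j,t_{j+1})$, the point $\eta$ lies on a geodesic between the regular antipodes $\gamma(t-\pi)$ and $\gamma(t)$. It therefore lies in their apartment, so $\eta=g_jy_j$ for a unit vector $y_j\in\fa$. Then $n_jy_j=y_{j-1}$. By the Bruhat decomposition, $y_j=y$ is independent of $j$ and is fixed by $n_j$. By (c), $\alpha(y)\geq0$ for $\alpha\in R_j$. Every root belongs to some $R_j$, so $y=0$, a contradiction.
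\end{proof}

\subsection{A model for the end}
Fix a taut polygon $\gamma$, and define the conical neighborhoods
\[ U_\eps=\{x\in\X:\max_tu_t(x)>(1-\eps)\rho(x)\}\ .\]
By \eqref{eq:ray}, each $x\in U_\eps$ is within $\sqrt{2\eps}\,\rho(x)$ of some $c_t(\rho(x))$. Tautness applied to $\eta=\gamma(t)$ shows that $\gamma$ is injective. Since $d(c_s(r),c_t(r))/r$ is nondecreasing, $t$ is determined by $x$ up to an error which tends to $0$ with $\eps$, provided $\rho(x)\geq1$.

We shall put polar coordinates on $U_\eps$ by gluing parallel sets.

\begin{lemma}[Gluing planes]\label{lem:glue}
Let $\iota,\iota'$ be planes for open intervals containing $\theta$. There is $Z\in\g$ such that $e^Z\iota$ stays at bounded distance from $\iota'$, and $|Z|_x\leq Ce^{-c\rho(x)}$ whenever $d(x,c_\theta(\rho(x)))\leq c\rho(x)$.
\end{lemma}

\begin{proof}
The unipotent radical of the stabilizer of $\xi=\gamma(\theta)$ acts transitively on the antipodes of $\xi$. Choose $e^Z$ in it, taking the antipode in the ideal circle of $\iota$ to the one in that of $\iota'$. It fixes all chambers containing $\xi$, and hence fixes $\gamma(t)$ for $t$ near $\theta$. Geodesics of length $<\pi$ are unique, so $e^Z\iota$ and $\iota'$ have the same parametrized ideal circle. The norm of $Z$ decays exponentially along $c_\theta$, and \eqref{eq:norms} gives the estimate.
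\end{proof}

Below, $|\theta-t|$ denotes distance in $\R/L\Z$. The \emph{degree} of a closed curve is the degree of $\theta$ along it.

\begin{proposition}[Model end]\label{prop:model}
There are constants $\eps_0,\rho_0,C_1>0$ and $\tau\geq0$, a smooth function $\kappa$ of mean zero on $\R/L\Z$, and a smooth map
\[ (r,\theta):U=U_{\eps_0}\cap\{\rho>\rho_0\}\to\R_+\times\R/L\Z \]
with the following properties. Give the target the metric $dr^2+(r+\kappa(\theta))^2d\theta^2$, and put
\[ \A(s)=\frac L2s^2+\frac{\tau^2}{2L}\log s\ .\]
Call $x\in U$ \textbf{good} if
\[ |W_t(x)-re^{i(\theta-t)}|\leq C_1\ \text{ for }|\theta-t|\leq\tfrac{2\pi}3\ ,\qquad u_t(x)\leq C_1\ \text{ for }|\theta-t|\geq\tfrac\pi2\ .\]
\begin{enumerate}[label=(\alph*)]
\item We have $\frac34\rho\leq r\leq\frac54\rho$, and the differential of $(r,\theta)$ has norm at most $1+Ce^{-c\rho}$.
\item A closed curve of degree $k$ in $\{r=s\}$ has length at least $|k|(\A'(s)-Cs^{-3})$.
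\item At a point which is not good, the Jacobian of $(r,\theta)$ on any tangent plane is at most $1-c$.
\item For large $R$, there is a smooth Jordan curve $\Gamma_R$ of good points, of degree one and length at most $CR$, on which $r>R$ and $\rho\leq R+\log R$. It bounds a Lipschitz disk of area at most $\A(R)+C$.
\end{enumerate}
\end{proposition}

It is essential that the error in (d) is bounded independently of $R$. For this we must track the holonomy around $\gamma$, which produces the logarithmic term.

\begin{proof}
\textbf{The holonomy.} Choose an increasing sequence $\theta_j$ with gaps less than $1$ and $\theta_{j+n}=\theta_j+L$. Choose planes $\iota_j$ for neighborhoods of $[\theta_j,\theta_{j+1}]$, with $\iota_{j+n}(w)=\iota_j(e^{-iL}w)$. Lemma \ref{lem:glue} at $\theta_j$ gives $Z_j=Z_{j+n}$ for the pair $\iota_{j-1},\iota_j$. Extend $\iota_0$ to an isometry $F_0:\C\times Y\to\mathcal P(\iota_0)$ and put $F_j=e^{Z_j}F_{j-1}$. Then $F_j$ parametrizes $\mathcal P_j=\mathcal P(\iota_j)$, and
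\[ F_{j+n}(e^{iL}w+a,\,gy)=F_j(w,y) \]
for some $a\in\C$ and some isometry $g$ of $Y$. Set $\tau=\lim_k d(y,g^ky)/k$.

Choose $p:\R\to\C$ with $p(\theta+L)=e^{iL}p(\theta)+a$ and $p'=ie^{i\theta}\kappa$. If $e^{iL}\neq1$, take $p$ constant and $\kappa=0$. Otherwise take $\kappa=\frac2L\Re(\bar a\,ie^{i\theta})$. For $w(r,\theta)=re^{i\theta}+p(\theta)$ we get $|dw|^2=dr^2+(r+\kappa)^2d\theta^2$. Let $\mathcal N$ be the space of triples $(r,\theta,y)$ with $r$ large, modulo $(r,\theta,y)\sim(r,\theta+L,gy)$. Give it the local product metric.\medskip

\textbf{The coordinates.} Let $x\in U$ lie near $c_t$, with $t$ near $[\theta_j,\theta_{j+1}]$. Write its nearest point in $\mathcal P_j$ as $F_j(w(r,\theta),y)$ with $\theta$ near $t$, and put $\Pi_j(x)=(r,\theta,y)$. The ray $c_t$ stays at bounded distance from $s\mapsto F_j(se^{it},y_0)$, for any fixed $y_0$. Hence $|r-\rho|+\rho|\theta-t|\leq C\sqrt{\eps_0}\,\rho+C$. The map $\Pi_j$ is locally $1$-Lipschitz, and $\Pi_j=\Pi_{j-1}\circ e^{-Z_j}$.

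Near $\theta_j$, interpolate by $\Pi(x)=\Pi_{j-1}(e^{-\chi Z_j}x)$. Here $\chi$ is a smooth function of the angle of $\Pi_{j-1}(x)$, rising from $0$ to $1$ on a short interval about $\theta_j$. For small $\eps_0$ and large $\rho_0$, this defines $\Pi:U\to\mathcal N$. Lemma \ref{lem:glue} gives $|d\Pi|\leq1+Ce^{-c\rho}$, which proves (a). A loop of degree $k$ at level $s$ in $\mathcal N$ has length at least $|k|\sqrt{L^2s^2+\tau^2}$, because $d(y,g^ky)\geq|k|\tau$. This proves (b).\medskip

\textbf{Good points.} We first show that a point $x$ as above, within distance $2$ of $\mathcal P_j$, is good. Let $|\theta-t|\leq2\pi/3$, and choose a plane $\iota'$ for an open interval containing $\theta$ and $t$. Let $Z$ be given by Lemma \ref{lem:glue} for $\iota_j,\iota'$. By compactness, finitely many $\iota'$ and $Z$ serve for all $(\theta,t)$ once $\eps_0$ is small. Then $x$ is within distance $3$ of $e^ZF_j(w(r,\theta),y)$. Since $e^ZF_j$ parametrizes $\mathcal P(\iota')$, we have
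\[ W_t(e^ZF_j(w,y))=e^{-it}w+O(1) \]
uniformly in $(w,y)$. This gives the first condition. It follows that $I(x)$ contains an interval of length $\pi-C/r$ centered at $\theta$. By Lemma \ref{lem:horo}(i), the rest of $I(x)$ has measure at most $C/r$. As $|\dot u_t|\leq\rho$, the second condition follows.

For (c), it now suffices to bound the Jacobian of the $\C$-component of the projection to $\mathcal P_j$ by $1-c$ at distance at least $1$. That projection factors through the projection to the convex $1$-neighborhood of $\mathcal P_j$. So we may assume the distance is exactly $1$. The transvections of $\mathcal P_j$ act cocompactly on such points, so we need only exclude the value $1$.

Suppose this value occurs at $\exp_q\xi$, with $\xi\perp\mathcal P_j$. For each $e$ tangent to $\C$ at $q$, there is then a Jacobi field along $s\mapsto\exp_qs\xi$ with $J(0)=e$, $J'(0)\perp e$ and $|J(1)|=|e|$. Convexity forces $|J|$ to be constant, so $[\xi,e]=0$. Thus $\xi$ is tangent to $\mathcal P_j$, a contradiction.\medskip

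\textbf{The comparison disk.} Take the Jordan decomposition $g=g_s\exp N$, with $N$ nilpotent and acting on the non-Euclidean factor of $Y$. The semisimple isometry $g_s$ attains its minimal displacement at some $y_0$. This displacement is $\tau$, since $d(y_0,e^{kN}y_0)=O(\log k)$. The Jacobson--Morozov theorem in the centralizer of $g_s$ gives $H$, fixed by $g_s$, with $[H,N]=2N$. The curve $q(r)=\exp(H\log\log r)y_0$ then satisfies
\[ d(q,gq)\leq\tau+\frac C{\log^2r}\ ,\qquad|q'|\leq\frac C{r\log r}\ .\]
Let $y(r,\cdot):[0,L]\to Y$ be the constant speed geodesic from $q(r)$ to $gq(r)$, extended equivariantly. By convexity, $|\partial_ry|\leq|q'|$. The graph of $y$ in $\mathcal N$, up to level $R$, therefore has area at most
\[ \int\big(1+\tfrac12|dy|^2\big)(r+\kappa)\,dr\,d\theta\leq\A(R)+C+C\int^\infty\frac{dr}{r\log^2r}\leq\A(R)+C\ .\]
Map this graph to $\X$ by $F_j(w,y)$, interpolating near $\theta_j$ by $e^{\chi(\theta)Z_j}F_{j-1}(w,y)$. By Lemma \ref{lem:glue}, this changes area elements by exponentially small factors, and $\Pi$ inverts the map up to an exponentially small error. Close the inner boundary with a fixed disk. Finally, let $\Gamma_R$ be a smooth Jordan curve of length $O(R)$, uniformly within $R^{-2}$ of the curve at level $R+1/R$. These last changes cost bounded area, which proves (d).
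\end{proof}

\section{From polygons to polynomials}\label{sec:plateau}

We now prove Theorem \ref{thm:B}. Let $\gamma$ be taut and full. By Morrey \cite{Mor48}, $\Gamma_R$ bounds a least-area disk $f_R:D\to\X$. This is a minimal surface, smooth up to the boundary \cite{HH70}, and $\Area(D)\leq\A(R)+C$. We regard functions on $\X$ as functions on $D$. \emph{No constant below depends on $R$.}

Our goal is to keep these disks from drifting away from the cone over $\gamma$.

\begin{proposition}[Confinement]\label{prop:confine}
For each $\eps\leq\min(\eps_0,\frac14)$ there is $\Lambda_\eps$ such that $f_R(D)\subset B(o,\Lambda_\eps)\cup U_\eps$ for all large $R$.
\end{proposition}

\subsection{A barrier}
Write $u_t^+=\max(u_t-C_0,0)$. We begin with a bound which still depends on $R$.

\begin{lemma}\label{lem:barrier}
Every point of $f_R(D)\setminus U_\eps$ satisfies $\rho^2\leq C_\eps R\log R$.
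\end{lemma}

\begin{proof}
Let $\Psi=\frac2\pi\int_0^L(u_t^+)^2dt$. Each $u_t$ is superharmonic on $D$ and $|\nabla u_t|\leq1$. So $\Delta\Psi\leq\frac4\pi|I(x)|\leq4$ weakly, and $\Phi=\rho^2-\Psi$ is subharmonic. The points of $\Gamma_R$ are good, so $\Psi\geq R^2-CR$ there. By the maximum principle, $\Phi\leq CR\log R$ on $D$.

Fix $x\neq o$. Since $|W_t|\leq\rho$, the function $t\mapsto\arcsin(u_t^+(x)/\rho(x))$ is $1$-Lipschitz. It vanishes off $I(x)$, so it exceeds $\sigma\in[0,\pi/2]$ on a set of measure at most $\pi-2\sigma$. If $x\notin U_\eps$, this gives
\[ \Psi\leq\frac4\pi\rho^2\int_0^{\pi/2}\min(\sin\sigma,1-\eps)^2\,d\sigma=(1-c_\eps)\rho^2 \]
with $c_\eps>0$. Thus $c_\eps\rho^2\leq\Phi\leq CR\log R$.
\end{proof}

\subsection{An area bound}
Suppose $\Lambda\geq\rho_0$ is such that $f_R(D)\cap\{\rho>\Lambda\}\subset U$. For $2\Lambda\leq s\leq R$, let $E_s$ be the component of $\{\rho>\Lambda,\ r>s\}\subset D$ containing $\partial D$. Put $D_s=D\setminus E_s$. If $s$ is a regular value of $r$, then $D_s$ is a finite union of disjoint closed disks. The degrees of their boundaries sum to one, by Stokes' theorem for $d\theta$ on $E_s$. Call a point of $D$ \emph{bad} if it is not a good point of $U$.

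\begin{lemma}\label{lem:area}
For $2\Lambda\leq a\leq R$ we have $\Area(D_a)\leq\A(a)+C$. If also $3\Lambda\leq a\leq\Lambda^2$ and $a$ is a regular value, the bad points of $D_a$ have area at most $C\Lambda^2$.
\end{lemma}

\begin{proof}
The coarea formula and Proposition \ref{prop:model}(a),(b) give
\[ \Area(E_a)\geq\int_a^R(1-Ce^{-cs})\operatorname{length}(\partial D_s)\,ds\geq\A(R)-\A(a)-C\ .\]
Subtract this from $\Area(D)\leq\A(R)+C$.

For the second claim, choose a regular value $a'\in[2\Lambda,3\Lambda]$. The form $(r+\kappa)\,dr\wedge d\theta$ has integral $\frac L2(a^2-a'^2)$ over $D_a\setminus D_{a'}$. This differs from the upper bound for $\Area(D_a)$ by $O(\Lambda^2)$. Now apply Proposition \ref{prop:model}(a),(c), and note that $\Area(D_{a'})\leq C\Lambda^2$.
\end{proof}

\subsection{Calibration and rigidity}
We shall see that a large subdisk is almost calibrated by $\omega$. This forces it to contain almost flat half-disks with a common center, and fullness places that center near $o$.

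\begin{proof}[Proof of Proposition \ref{prop:confine}]
Let $x_0$ maximize $\rho$ on $D\setminus f_R^{-1}(U_\eps)$, and put $\Lambda=\rho(x_0)$. Suppose that $\Lambda\to\infty$ along a sequence $R\to\infty$. The point $x_0$ is interior, by Proposition \ref{prop:model}(d). Since $\rho^2$ has no interior local maximum,
\begin{equation}\label{eq:x0}
\max_tu_t(x_0)=(1-\eps)\Lambda\ .
\end{equation}

\textbf{Step 1: a good level curve.} By Lemma \ref{lem:barrier}, $\Lambda^{4/3}=o(R)$. Lemma \ref{lem:area} and the coarea formula give a regular value $s\in[\Lambda^{4/3},2\Lambda^{4/3}]$ such that $\partial D_s$ has length at most $Cs$, and its bad part has length at most $C\Lambda^{2/3}$. Let $D'$ be a component of $D_s$ whose boundary has degree $k\geq1$. This boundary has length at least $cs$, so it contains good points.

On $\partial D'$, let $e$ be a large multiple of one plus the arclength to the nearest good point. Then
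\[ \sup e\leq C\Lambda^{2/3}\ ,\qquad\int_{\partial D'}e\leq Cs+C\Lambda^{4/3}\leq Cs\ ,\]
and on $\partial D'$ we have
\begin{equation}\label{eq:bdry}
|W_t-se^{i(\theta-t)}|\leq e\ \text{ for }|\theta-t|\leq\tfrac{3\pi}5\ ,\qquad u_t\leq e\ \text{ for }|\theta-t|\geq\tfrac\pi2\ .
\end{equation}

\textbf{Step 2: the calibration.} Let $J_t\in[-1,1]$ be the Jacobian of $W_t$ on $D$. On $\partial D'$, put $\hat u+i\hat v=se^{i(\theta-t)}$ where $|\theta-t|\leq\pi/2$, and $\hat u=0$ elsewhere. Stokes' theorem and integration by parts give
\begin{align*}
\int_{D'\cap\{u_t>C_0\}}J_t\,dA&=\int_{\partial D'}u_t^+\,d\dot u_t\\
&=\int_{\partial D'}\hat u\,d\hat v+\int_{\partial D'}(u_t^+-\hat u)\,d\dot u_t-\int_{\partial D'}(\dot u_t-\hat v)\,d\hat u\ .
\end{align*}
The first term is $k\pi s^2/2$. The other two are $O(s)$ by \eqref{eq:bdry}. Define
\[ \mathcal E_t=\int_{D'\cap\{u_t>C_0\}}(1-J_t)\,dA\geq0\ .\]
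Integrate in $t$, and use Lemmas \ref{lem:horo}(i) and \ref{lem:area}:
\[ \frac{kL}2s^2-Cs+\frac1\pi\int_0^L\mathcal E_t\,dt\leq\frac1\pi\int_{D'}|I(x)|\,dA\leq\Area(D')\leq\Area(D_s)\leq\frac L2s^2+Cs\ .\]
Hence $k=1$, $\int\mathcal E_t\,dt\leq Cs$, and $\Area(D_s\setminus D')\leq Cs$. By monotonicity, the component of $D_s$ containing $x_0$ has area at least $cs^2$. So $x_0\in D'$. By the maximum principle, $\rho\leq Cs$ on $D'$.\medskip

\textbf{Step 3: almost flat half-disks.} Let $\mathcal T=\{t:\mathcal E_t\leq\Lambda^{3/2}\}$. Its complement has measure $O(\Lambda^{-1/6})$. Put $\delta=\Lambda^{17/18}$, so that
\[ s\Lambda^{3/2}\leq2\delta^3\ ,\qquad \Lambda^2/s\leq\Lambda^{2/3}=o(\delta)\ ,\qquad\delta=o(\Lambda)\ .\]
Let $H_t=\{x\in D':u_t(x)\geq2\delta,\ |W_t(x)|\leq s/2\}$. We claim that for $t\in\mathcal T$ and $x,x'\in H_t$,
\begin{equation}\label{eq:QI}
|W_t(x)-W_t(x')|\leq d(x,x')\leq|W_t(x)-W_t(x')|+C\delta\ ,
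\end{equation}
where $d$ is the distance in $\X$. Only the second inequality needs proof.

By \eqref{eq:bdry}, the curve $W_t(\partial D')$ misses the convex set $\Omega=\{\Re\zeta\geq\delta,\ |\zeta|\leq3s/4\}$ and winds once around it. So $W_t|_{D'}$ has degree one over $\Omega$. For $\psi\geq0$ supported in $\Omega$, it follows that
\begin{equation}\label{eq:push}
\int_{D'}\psi\circ W_t\,dA\leq\int_\Omega\psi+\mathcal E_t\sup\psi\ .
\end{equation}
The disk of radius $\delta$ about $W_t(x)$ thus has preimage of area at most $\pi\delta^2+\mathcal E_t$. By monotonicity, the part of this preimage within distance $\delta$ of $x$ has area at least $\pi\delta^2$. The remainder has area at most $\mathcal E_t$.

Let $\alpha$ be a smooth nonnegative two-form supported in that disk, with integral one and density at most $C/\delta^2$. Let $\alpha'$ be its translate by $\mathbf v=W_t(x')-W_t(x)$. The function $G=d(x,\cdot)$ is $1$-Lipschitz and at most $Cs$ on $D'$. Hence
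\[ \int_{D'}G\,W_t^*\alpha=G(x)+O(\delta+s\mathcal E_t/\delta^2)=O(\delta)\ ,\]
and likewise $\int_{D'}G\,W_t^*\alpha'=G(x')+O(\delta)$. Sliding $\alpha$ along $\mathbf v$ gives $\alpha'-\alpha=d\sigma$, where $\sigma$ is supported in $\Omega$, $\int|\sigma|\leq|\mathbf v|$ and $|\sigma|\leq C/\delta$. By Stokes' theorem and \eqref{eq:push},
\[ G(x')\leq\Big|\int_{D'}dG\wedge W_t^*\sigma\Big|+C\delta\leq|\mathbf v|+C\mathcal E_t/\delta+C\delta\ .\]
This proves \eqref{eq:QI}.\medskip

\textbf{Step 4: distant reference points.} Let $t\in\mathcal T$. The image $W_t(D')$ contains $\Omega$, and the image of the bad points has area at most $C\Lambda^2$. So for each $|\beta|\leq\pi/2$ there is a good point $x_\beta\in H_t$ with
\[ \zeta_\beta:=W_t(x_\beta)=\tfrac s5e^{i\beta}+O(\Lambda)\ .\]
Since $u_t(x_\beta)>C_1$, goodness gives $\theta(x_\beta)=t+\beta+o(1)$ and
\begin{equation}\label{eq:ref}
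W_{t'}(x_\beta)=e^{i(t-t')}\zeta_\beta+O(1)\qquad\text{for }|t'-t-\beta|\leq\pi/2\ .
\end{equation}
Let $x\in H_t$ with $|W_t(x)|\leq\Lambda$. Then
\[ |\zeta_\beta-W_t(x)|\leq\Re\big(e^{-i\beta}(\zeta_\beta-W_t(x))\big)+C\Lambda^2/s\ .\]
Combining this with \eqref{eq:QI} and \eqref{eq:ref}, we obtain
\begin{equation}\label{eq:lower}
u_{t+\beta}(x)\geq u_{t+\beta}(x_\beta)-d(x,x_\beta)\geq\Re\big(e^{-i\beta}W_t(x)\big)-C\delta\ .
\end{equation}

\textbf{Step 5: the common center.} For $t\in\mathcal T$, choose $p_t\in H_t$ with $W_t(p_t)=C_2\delta$, where $C_2$ is a large constant. Let $t'\in\mathcal T$ with $|t-t'|\leq\pi/4$. By \eqref{eq:ref}, the three points $x_\beta$ with $\beta=0,\pm\pi/8$ lie in $H_t\cap H_{t'}$. So does $p_t$. Indeed, $u_{t'}(p_t)\geq2\delta$ by \eqref{eq:lower}, and
\[ |W_{t'}(p_t)|\leq|W_{t'}(x_\beta)|+d(p_t,x_\beta)\leq\tfrac25s+O(\Lambda)\ .\]
Put $\zeta=e^{i(t'-t)}W_{t'}(p_t)$. Computing $d(p_t,x_\beta)$ by \eqref{eq:QI} for both $t$ and $t'$ gives $|\zeta-\zeta_\beta|=|\zeta_\beta|+O(\delta)$. Squaring,
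\[ |\zeta|^2-2\langle\zeta,\zeta_\beta\rangle=O(s\delta)\qquad(\beta=0,\pm\pi/8)\ .\]
Subtracting these equations from one another gives $\zeta=O(\delta)$. By \eqref{eq:QI}, $d(p_t,p_{t'})\leq C\delta$.

Any two times in $\mathcal T$ are joined by boundedly many such steps. So $d(p_t,p_{t'})\leq C\delta$, and hence $u_{t'}(p_t)\geq-C\delta$, for all $t,t'\in\mathcal T$. Since $|\dot u|\leq\rho$, we get $u_{t'}(p_t)\geq-C\delta-C\Lambda^{-1/6}\rho(p_t)$ for every $t'$. Lemma \ref{lem:horo}(ii) now yields $\rho(p_t)\leq C\delta$.\medskip

\textbf{Conclusion.} By \eqref{eq:x0}, there is $t\in\mathcal T$ with $u_t(x_0)\geq\Lambda/2$. Then $x_0\in H_t$. Apply \eqref{eq:QI}, and then \eqref{eq:lower} with $\beta=\arg W_t(x_0)$:
\[ \Lambda\leq d(p_t,x_0)+C\delta\leq|W_t(x_0)|+C\delta\leq u_{t+\beta}(x_0)+C\delta\leq(1-\eps)\Lambda+C\delta\ .\]
This contradicts $\delta=o(\Lambda)$.
\end{proof}

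\subsection{The limit plane}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The disk $f_R(D)$ is not contained in $U$, because its boundary has degree one. By Proposition \ref{prop:confine}, it meets a fixed ball. Identify $D$ with the unit disk so that $f_R(0)$ lies in that ball.

Let $M_R(\sigma)$ be the mean of $\varphi=\log(1+\rho^2)$ on $|z|=\sigma$. It is convex in $\log\sigma$. By conformality, its slope is at most $\frac1{2\pi}\int_{\Gamma_R}2/\rho\leq C$. Also $M_R(0)\leq C$ and $M_R(1)\to\infty$. Choose $\sigma_R$ with $M_R(\sigma_R)=M_R(0)+1$. The slope bound forces $\sigma_R\to0$.

For the maps $z\mapsto f_R(\sigma_Rz)$, the circular means of $\varphi$ are at most $C\log(2+|z|)$. As $\varphi$ is nonnegative and subharmonic, these maps are locally uniformly bounded. They subconverge smoothly to a conformal harmonic map $f:\C\to\X$. It is nonconstant by the choice of $\sigma_R$, and polynomial by Lemma \ref{lem:growth}. It cannot extend over $\infty$, since harmonic spheres in $\X$ are constant. By Proposition \ref{prop:end}, $f$ is complete, proper, and asymptotic to a polygon $\gamma'$ of some length $L'$.

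By Proposition \ref{prop:confine} and \eqref{eq:ray}, the point $f(z)$ is at distance $o(\rho)$ from a ray to $\gamma$ as $z\to\infty$. So $\gamma'$ lies in the image of $\gamma$. Since $\gamma$ is injective, $\gamma'$ is a cover of $\gamma$ and $L'$ is a multiple of $L$. For large $r$, Lemma \ref{lem:area} bounds the area of $f_R^{-1}(B(o,r))\subset D_{5r/4}$ by $\A(5r/4)+C$. Passing to the limit and using \eqref{eq:JM}, we get $L'\leq\frac{25}{16}L$. Hence $L'=L$, and $\gamma'$ is $\gamma$ up to an isometry of the circle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Suppose the surface has genus $g$ and $k$ ends. By \eqref{eq:JM} and $L_j\geq2\pi$, we have $\int|K|\geq4\pi(g+k-1)$. So $g=0$ and $k=1$. Then $\int|K|=L_1-2\pi$ lies in $\frac{2\pi}{d_i}\Z$ for some $i$, so it vanishes. By the Gauss equation, the surface is flat and totally geodesic.

Now let $\X$ be irreducible of rank at least two. The unit circle of a Coxeter plane is regular, and a Coxeter element rotates it by $2\pi/h$, where $h\geq3$. Theorems \ref{thm:B} and \ref{thm:C} give a proper minimal plane with $L=2\pi(1+1/h)$. Its density at infinity is $1+1/h<2$. By monotonicity it has no branch points and no double points. Finally, \eqref{eq:JM} gives $\int|K|=2\pi/h$.
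\end{proof}

\end{document}
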